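\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\SL}{\mathcal L}
\newcommand{\SF}{\mathcal F}
\newcommand{\SB}{\mathcal B}
\newcommand{\hg}{\hat g}
\newcommand{\Near}{\operatorname{Near}}
\newcommand{\Rec}{\operatorname{Rec}}
\newcommand{\hf}{h^{\mathrm{fold}}}
\newcommand{\ao}{{\alpha\to0}}
\newcommand{\oa}{{0\to\alpha}}
\newcommand{\al}{{\alpha\to\alpha}}

\begin{document}

\title{The Ruelle--Perron--Frobenius theorem and fast decay of correlations for almost every local diffeomorphism}
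\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a Ruelle--Perron--Frobenius theorem that assumes neither expansion nor hyperbolicity. Let $f$ be a $C^r$ local diffeomorphism of degree $N\ge2$ of a closed manifold, $2\le r<\infty$, and let $\phi$ be a H\"older potential with $\max\phi-\min\phi<\log N$. For almost every $C^r$-small perturbation of $f$, the normalized iterates of the transfer operator on H\"older functions approach a finite-dimensional space, uniformly and exponentially fast. There are finitely many ergodic equilibrium states for the folding entropy, and up to a period each has exponential decay of correlations. In particular, the preimages of every point equidistribute exponentially fast. The proof is an induction on scales, in which the branching of preimages takes over the role usually played by contraction.
\end{abstract}

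\section{Introduction}

For a mixing expanding map and a H\"older potential, the thermodynamic formalism rests on one statement: the normalized iterates of the transfer operator converge exponentially fast~\cite{Ru1}. The equilibrium state, its uniqueness and its statistical properties all follow from it. The classical proof uses the contraction of inverse branches, which makes the operator improve regularity.

Much work has gone into weakening the expansion. Following Oliveira and Viana~\cite{OV}, Arbieto and Matheus~\cite{AM} studied the transfer operator for open classes of non-uniformly expanding local diffeomorphisms and potentials of small oscillation. They asked whether the theory extends to more general potentials and beyond the expanding situation. Larger classes were treated in~\cite{VV,CV,RV}, always under hypotheses that force most inverse branches to contract. The same mechanism underlies the theory for rational maps~\cite{Ly,DPU}. A different approach, through strong positive recurrence, gives exponential mixing of measures of maximal entropy under assumptions that make these measures hyperbolic~\cite{BCS,BLT,DL}.

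Far less is known about the transfer operator when inverse branches stretch some directions, although this happens robustly, even without a dominated splitting~\cite{ACS}. For hyperbolic repellers, Mihailescu~\cite{Mi} described time averages along the preimages of Lebesgue typical points. For the potential $-\log|\det Df|$, Tsujii~\cite{Ts2} proved quasi-compactness on a Sobolev space when the map is virtually expanding; see also~\cite{An}, and~\cite{DD} for random diffeomorphisms. These last results use $L^2$ estimates with respect to volume. For other potentials the reference measure is usually singular, and we know of no general convergence theorem without a hyperbolicity assumption.

We show that for typical maps no such assumption is needed. Informally, our main result is:

\begin{quote}
\emph{Take any $C^r$ local diffeomorphism of degree $N\ge2$ and any H\"older potential with $\max\phi-\min\phi<\log N$. After almost every $C^r$-small perturbation of the map, the Ruelle--Perron--Frobenius theorem holds with an exponential rate and a finite-dimensional leading part. The operator produces finitely many ergodic measures, and up to a period each has exponential decay of correlations.}
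\end{quote}

The dimension, the homotopy class and the signs of the Lyapunov exponents are unrestricted. For $\phi=0$ we obtain a real counterpart of the equidistribution of preimages under rational maps, with no exceptional points. The measures we construct maximize the \emph{folding} entropy plus the integral of $\phi$. They are classical equilibrium states in the non-uniformly expanding classes mentioned above, but not in general; see Section~\ref{s.final}.

The idea is as follows. We perturb the map by a random field having independent components at all scales. Distinct backward branches of a point seldom visit the same small ball. For a while, therefore, they feel the small scales of the field as a noise that is independent in time. A moment estimate makes this precise, and an induction on scales transfers decay estimates from noisy operators to the operator of the perturbed map itself. Localized random perturbations were used for endomorphisms by Tsujii~\cite{Ts1}, and our field resembles the ``randelette'' expansions of Chulaevsky~\cite{Ch}. The moment estimate is in the spirit of the trace method for random graphs~\cite{Bo}, and the induction recalls the renormalization of random walks in random environments~\cite{BK}. No result from these four papers is used.

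Section 2 describes the perturbations and states the theorems. Section 3 contains the probabilistic argument and the proof of convergence. Section 4 constructs and counts the equilibrium states. Section 5 establishes their statistical properties and the equidistribution of preimages. Section 6 comments on the hypotheses.

Three questions remain open here:
\begin{itemize}
\item Does the exponential rate persist for $C^\infty$ perturbations? The rate we prove degenerates as $r\to\infty$.
\item Do the conclusions hold on an open and dense set of maps?
\item Can the method reach classical equilibrium states of saddle type, or maps with critical points?
\end{itemize}

\section{Preliminaries}

Throughout, $M$ is a closed connected smooth manifold of dimension $d\ge1$, embedded in $\R^D$, with the induced metric and normalized volume. We write $\|u\|$ for the supremum norm and $\|u\|_\beta$ for the $C^\beta$ norm. For an operator $T$, $\|T\|$ is its norm on $C^0$ and $\|T\|_\ao$ is its norm from $C^\alpha$ to $C^0$. The norms $\|T\|_\oa$ and $\|T\|_\al$ are defined likewise.

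\subsection{The class of transformations and potentials}

Fix an integer $r\ge2$ and a real potential $\phi\in C^\alpha(M)$, $0<\alpha\le1$. The only assumption on the map is:

\medskip
(H1) $f:M\to M$ is a $C^r$ local diffeomorphism, and each point has $N\ge2$ preimages.
\medskip

For a map $g$ satisfying (H1), the transfer operator and its spectral radius on $C^0$ are
\[
\SL_gu(x)=\sum_{g(y)=x}e^{\phi(y)}u(y),\qquad \lambda(g)=\lim_{n\to\infty}\|\SL_g^n1\|^{1/n}.
\]
Write $S_n\phi=\sum_{i<n}\phi\circ g^i$. Our condition on the potential says that no single branch carries the growth of $\SL_g^n$:

\medskip
(H2) $\displaystyle\lim_{n\to\infty}\tfrac1n\max S_n\phi<\log\lambda(g)$.
\medskip

This is the analogue of the condition $\sup\phi<P(\phi)$ for rational maps~\cite{DPU}. Since $\lambda(g)\ge Ne^{\min\phi}$, it holds for \emph{every} $g$ of degree $N$ when $\max\phi-\min\phi<\log N$.

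A $g$-invariant probability $\mu$ disintegrates over the fibers of $g$ as
\[
\mu=\int\sum_{g(y)=x}p_\mu(y)\,\delta_y\;d\mu(x).
\]
Its \emph{folding entropy}~\cite{Ru2} is $\hf_\mu=-\int\log p_\mu\,d\mu$. A \emph{folding equilibrium state} is an invariant probability that maximizes $\hf_\mu+\int\phi\,d\mu$.

We now define the perturbations. Let $\pi$ be the nearest point projection from a tubular neighborhood onto $M$. Fix a smooth function $\zeta\ge0$, supported in $(-1,1)^D$, with $\sum_{a\in\Z^D}\zeta(x-a)=1$. Let $\Omega$ be the space of families $\omega=(\omega_{k,a})_{k\ge0,\,a\in\Z^D}$ of vectors in the closed unit ball of $\R^D$. Let $\PP$ be the probability on $\Omega$ under which these vectors are independent, with a common density $\varrho\in C^\infty(\R^D)$. Put
\[
v_\omega(x)=\varepsilon\sum_{k\ge0}e^{-(r+1)k}\sum_{a\in\Z^D}\omega_{k,a}\,\zeta(e^kx-a),
\]
\[
\Phi_\omega(x)=\pi(x+v_\omega(x)),\qquad g_\omega=\Phi_\omega^{-1}\circ f .
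\]
The $C^r$ norm of $v_\omega$ is $O(\varepsilon)$. We fix any sufficiently small $\varepsilon>0$, so that the $\Phi_\omega$ are $C^r$ diffeomorphisms close to the identity. As $\varepsilon\to0$, the maps $g_\omega$ tend to $f$ in the $C^r$ topology, uniformly in $\omega$. Note that
\begin{equation}\label{e.kick}
\SL_{g_\omega}u=(\SL_fu)\circ\Phi_\omega .
\end{equation}
The randomness only serves to choose the map, which is then iterated deterministically.

\subsection{Statement of the main theorems}

\begin{maintheorem}\label{t.A}
Let $f$ satisfy \textup{(H1)} and let $\phi$ be H\"older. For $\PP$-almost every $\omega$ such that $g=g_\omega$ satisfies \textup{(H2)}, the following holds, with $\SL=\SL_g$ and $\lambda=\lambda(g)$.

There is a finite-dimensional $\SL$-invariant space $E\ne0$ of complex H\"older functions, on which all eigenvalues of $\SL$ have modulus $\lambda$. There is a linear map $\Pi$ from the space of all H\"older functions onto $E$ such that, for each $\beta\in(0,1]$ and some $C>0$, $\tau<1$,
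\begin{equation}\label{e.RPF}
\|\lambda^{-n}\SL^n(u-\Pi u)\|\le C\tau^n\|u\|_\beta\qquad(n\ge0,\ u\in C^\beta).
\end{equation}
\end{maintheorem}

\begin{maintheorem}\label{t.B}
For every map $g$ as in Theorem~\ref{t.A}:
\begin{enumerate}
\item The maximum of $\hf_\mu+\int\phi\,d\mu$ is attained and equals $\log\lambda$. The folding equilibrium states are the convex combinations of finitely many ergodic ones.
\item Each ergodic one is of the form $\mu=\frac1p(\mu_1+\dots+\mu_p)$, where $g_*$ permutes the mutually singular probabilities $\mu_i$ cyclically. For each $\beta\in(0,1]$ there are $C>0$ and $\tau<1$ with
\[
\Big|\int (w\circ g^{pn})\,u\,d\mu_i-\int w\,d\mu_i\int u\,d\mu_i\Big|\le C\tau^n\|w\|_{L^\infty(\mu)}\|u\|_\beta .
\]
For real H\"older $u$, the law of $n^{-1/2}(S_nu-n\int u\,d\mu)$ under $\mu$ converges to a centered Gaussian law, possibly degenerate.
\item Suppose that $g$ is topologically exact, that is, every non-empty open set has an iterate equal to $M$. Then there are a H\"older function $h>0$ and a measure $\nu$ with $\SL h=\lambda h$, $\SL^*\nu=\lambda\nu$ and
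\[
\Big\|\lambda^{-n}\SL^nu-h\int u\,d\nu\Big\|\le C\tau^n\|u\|_\beta .
\]
The measure $h\nu$ is the only folding equilibrium state, and $p=1$.
\end{enumerate}
\end{maintheorem}

\begin{maintheorem}\label{t.C}
Let $f$ satisfy \textup{(H1)}. For $\PP$-almost every $\omega$, the map $g=g_\omega$ has the following property. There are $p\ge1$, finitely many probabilities $\nu_i$ that are invariant and exponentially mixing under $g^p$, and H\"older functions $w_i\ge0$ with sum $1$, such that for each $\beta\in(0,1]$ and some $C>0$, $\tau<1$,
\[
\Big|\frac1{N^{pn}}\sum_{g^{pn}(y)=x}u(y)-\sum_iw_i(x)\int u\,d\nu_i\Big|\le C\tau^n\|u\|_\beta
\quad\text{for \emph{every} }x\in M .
\]
\end{maintheorem}

Since $\varepsilon$ can be arbitrarily small, for each H\"older potential with $\max\phi-\min\phi<\log N$ these conclusions hold on a dense subset of the space of all $C^r$ local diffeomorphisms of degree $N$.

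\section{The Ruelle--Perron--Frobenius operator}

\textbf{Standing conventions of this section.} We fix $\chi\in(0,1]$ and a number $\tilde\lambda\in[Ne^{\min\phi},Ne^{\max\phi+1}]$, and put $L_\omega=\tilde\lambda^{-1}\SL_{g_\omega}$. Operators are identified with their kernels, so they act on bounded Borel functions. The adjoint of $L_\omega$ with respect to volume is
\[
L_\omega^\dagger u=\tilde\lambda^{-1}e^\phi\,|\det Dg_\omega|\;u\circ g_\omega .
\]
Choose $\Lambda\ge1$ and $\rho_0>0$, independent of $\omega$ and $\tilde\lambda$, with two properties. Each $g_\omega$ is $e^\Lambda$-Lipschitz and injective on balls of radius $\rho_0$. The operators $L_\omega$ and $L_\omega^\dagger$ have norm at most $e^\Lambda$ on $C^0$ and on $C^\alpha$. Define, in this order,
\begin{equation}\label{e.const}
\begin{gathered}
b=\lceil20\Lambda/\alpha\rceil,\qquad K=(r+1)(D+1)b+1,\qquad c=\frac{\chi}{36},\qquad c_1=\frac{\alpha c}{8d},\\
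\ell=\Big\lceil\frac{K+2}{c_1}\Big\rceil,\qquad A=10\ell^2,\qquad \eta=\min\Big\{\frac{c_1}4,\frac1{2A}\Big\},\qquad\kappa=\frac\eta{2\ell}.
\end{gathered}
\end{equation}
None of these numbers depends on $\tilde\lambda$. Note that $\ell\ge32$ and $A\ge K\ge\Lambda$. The integer $m_0$ is large in terms of all these data, $m\ge m_0$, and $C$ denotes constants independent of $m_0$, $m$ and $\omega$.

\subsection{Averaging over the small scales}

Put $\delta=\delta(m)=e^{-bm}$. Let $\SF_m$ be the $\sigma$-algebra generated by the $\omega_{k,a}$ with $k<bm$. Let $\Omega_m(\omega)$ be the set of all $\omega'$ that agree with $\omega$ in these coordinates.

A \emph{level-$m$ operator} is an average of the operators $L_{\omega'}$ with respect to some probability on $\Omega_m(\omega)$. Examples are $L_\omega$ itself and $\bar L_{m'}$ for $m'\ge m$, where
\[
\bar L_m=\EE[L_\omega\mid\SF_m].
\]
Let $\hg$ be the map obtained by setting all $\omega_{k,a}$ with $k\ge bm$ equal to zero. For $\omega'\in\Omega_m(\omega)$, the $C^1$ distance between $g_{\omega'}$ and $\hg$ is $O(\delta^r)$, and the same holds for the corresponding maps $\Phi$. As $r\ge2$, any two level-$m$ operators satisfy
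\begin{equation}\label{e.close}
\|L-L'\|_\ao\le\delta^\alpha,\qquad\|L^\dagger-L'^\dagger\|_\ao\le\delta^\alpha .
\end{equation}

A product of $n$ level-$m$ operators is an average of products $L_{\omega_1}\cdots L_{\omega_n}$ with $\omega_t\in\Omega_m(\omega)$. Such a product is a sum over \emph{paths} $x_0,\dots,x_n$ with $g_{\omega_t}(x_t)=x_{t-1}$. The \emph{weight} of a path is $\prod_{t=1}^n\tilde\lambda^{-1}e^{\phi(x_t)}$. Since $d(\hg x_t,x_{t-1})\le\delta$, every path satisfies
\begin{equation}\label{e.path}
d(\hg^ix_t,x_{t-i})\le\delta e^{\Lambda i}\qquad(0\le i\le t).
\end{equation}

\begin{definition}
We call $\omega$ \emph{$m_0$-admissible} if the following hold at level $m_0$:
\begin{itemize}
\item every product of operators has norm at most $m_0$;
\item every product of $n\ge m_0$ operators has norm at most $1/2$;
\item every path of length $n\ge m_0$ has weight at most $e^{-\chi n}$.
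\end{itemize}
\end{definition}

Admissibility is an $\SF_{m_0}$-measurable event, and its three bounds then hold at every level $m\ge m_0$. Put
\[
S=(\bar L_{m_0})^{m_0},\qquad F(L)=L^{m_0}-S .
\]
For admissible $\omega$ and any level-$m_0$ operator $L$, we have $\|F(L)\|\le1$. The operator $S$ is smoothing. Our goal is to show that subtracting it removes all the slowly decaying modes.

\begin{proposition}\label{p.main}
Let $\kappa_0=\kappa/(2A)$. Outside an event of probability at most $Ce^{-m_0}$, every $m_0$-admissible $\omega$ satisfies
\[
\sup_{n\ge0}\;e^{\kappa_0m_0n}\,\|F(L_\omega)^n\|_\ao<\infty .
\]
\end{proposition}

Until the end of its proof we assume that $\omega$ is admissible, and we put $m_j=A^jm_0$.

\begin{lemma}\label{l.smooth}
For every $n\ge1$ we have $\|\bar L_m^n\|_\oa\le e^{Km}$. Moreover, each measure $\bar L_m^n(x,\cdot)$ has a density of $C^\alpha$ norm at most $e^{Km}$.
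\end{lemma}

\begin{proof}
Let $k=bm$ and $x_0\in M$. There is $a$ such that $\zeta(e^kx-a)\ge2^{-D-1}$ on the ball of radius $\delta/C$ around $x_0$. On this ball,
\[
x+v_\omega(x)=w(x)+s(x)\,\omega_{k,a},\qquad s(x)=\varepsilon\delta^{r+1}\zeta(e^kx-a),
\]
where $w$ is $C$-Lipschitz and does not involve $\omega_{k,a}$. Given the other variables, $x+v_\omega(x)$ has density $s(x)^{-D}\varrho\big((z-w(x))/s(x)\big)$ at $z\in\R^D$. The Lipschitz norm of this function of $(x,z)$ is at most $C\delta^{-(r+1)(D+1)}=Ce^{(K-1)m}$.

Average over the remaining variables with $k\ge bm$, and integrate along the fibers of $\pi$. We find that, given $\SF_m$, the point $\Phi_\omega(x)$ has a density $t(x,y)$ on $M$ with Lipschitz norm at most $Ce^{(K-1)m}$. By~\eqref{e.kick}, the kernel of $\bar L_m$ has density
\[
\tilde\lambda^{-1}\,t(x,f(y))\,e^{\phi(y)}\,|\det Df(y)| ,
\]
whose $C^\alpha$ norm on $M\times M$ is at most $Ce^{(K-1)m}$. Finally, $\|\bar L_m^{n-1}\|\le m$. The first claim follows by writing $\bar L_m^n=\bar L_m\bar L_m^{n-1}$, and the second by writing $\bar L_m^n=\bar L_m^{n-1}\bar L_m$.
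\end{proof}

The next lemma says that products containing $S$ hardly feel the small scales.

\begin{lemma}\label{l.tiny}
Let $m=m_j$ with $j\ge1$, and put $\Gamma(L)=F(L)^{m/m_0}-L^m$. For level-$m$ operators $L,L'$ and $i=1,2$,
\[
\|\Gamma(L)-\Gamma(L')\|\le e^{-2m},\qquad
\big\|\big(F(L')^{im/m_0}-L'^{\,im}\big)(L^m-L'^m)\big\|\le e^{-2m}.
\]
\end{lemma}

\begin{proof}
Expand the powers of $F$, and telescope the differences. Each operator in the statement becomes a signed sum of at most $m4^m$ words of length at most $3m$. Each word has exactly one letter $L-L'$ and at least one letter $S$. Its other letters are $L$ or $L'$.

Since $Km_0\le m$, the bounds of Lemma~\ref{l.smooth} for $S$ are at most $e^m$. Suppose there is an $S$ to the right of $L-L'$, and take the nearest one. It maps $C^0$ into $C^\alpha$, the letters in between act on $C^\alpha$, and~\eqref{e.close} applies. So the word has norm at most $e^{(3\Lambda+1)m}\delta^\alpha$. Otherwise, take the nearest $S$ on the left. The same argument, applied to the densities of $S(x,\cdot)$ and to the adjoint operators, gives the same bound. We conclude because $\delta^\alpha\le e^{-20\Lambda m}$.
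\end{proof}

\subsection{Backward paths seldom meet}

Put $\sigma=\delta e^{4\Lambda m}$ and, for $z\in M$,
\begin{align*}
\Near(z)&=\{y: d(\hg^iy,z)\le\sigma\text{ for some }0\le i\le2m\},\\
\Rec&=\{y: d(\hg^iy,\hg^{i'}y)\le\sigma\text{ for some }0\le i\le2m,\ i<i'\le3m\}.
\end{align*}

\begin{lemma}\label{l.spread}
Let $T$ be a product of $3m$ level-$m$ operators. Then $T1_{\Near(z)}$ and $T1_{\Rec}$ are everywhere at most $Cm^4e^{-\chi m}$.
\end{lemma}

\begin{proof}
We may assume that $T=L_{\omega_1}\cdots L_{\omega_{3m}}$. Fix the index $i$, and also $i'$ in the case of $\Rec$; there are at most $Cm^2$ choices. Consider a path that ends at a point $y=x_{3m}$ of the corresponding set. Let $t=3m-i$, so that $t\ge m$, and let $0\le k<m$.

In the case of $\Near(z)$, \eqref{e.path} shows that $x_{t-k}$ is within $3\delta e^{5\Lambda m}<\rho_0$ of $\hg^kz$.

In the case of $\Rec$, consider the four points
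\[
x_{t-k},\qquad \hg^{i+k}y,\qquad \hg^{i'+k}y,\qquad \hg^{i'-i-1}x_{t-k-1}.
\]
Their consecutive distances are at most $\delta e^{6\Lambda m}$. So the first point is within $\rho_0$ of the last one.

In both cases $x_{t-k}$ is a preimage of $x_{t-k-1}$ lying in a ball of radius $\rho_0$ that is determined by $x_{t-k-1}$. There is at most one such preimage. Thus $x_{t-m}$ determines the next $m$ steps, whose weight is at most $e^{-\chi m}$. The steps before them, and the steps after them, have total weight at most $m_0$ each.
\end{proof}

\subsection{A moment estimate}

In this subsection and the next, $m=m_j$ and all probabilities are conditional on $\SF_m$. We write
\[
\bar L=\bar L_m,\qquad L=\bar L_{Am},\qquad P=\bar L^m,\qquad\Delta=L^m-P .
\]
Thus $\bar L$ and $P$ are deterministic, $L$ is random, $\EE L=\bar L$ and $\|\Delta\|\le1$.

\begin{lemma}\label{l.moment}
Fix $n\ge8$ and an even integer $p\ge2$, and let $m_0$ be large in terms of them. Let
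\[
W=V_1\Delta V_2\Delta\cdots V_n\Delta ,
\]
where each $V_i$ is the identity, or $P$, or $V_i'P^2$ for some deterministic real kernel $V_i'$ of norm at most $1$. Then, for every $x\in M$ and every deterministic real function $\psi$ with $|\psi|\le1$,
\[
\big(\EE\,|W\psi(x)|^p\big)^{1/p}\le C(n,p)\,e^{-cm(n-8)} .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: localization.} Partition $M$ into finitely many Borel cells $R$ of diameter at most $\delta$, and choose $y_R\in R$. For $1\le i\le m$, let $B_i$ be the closed ball of radius $2\delta e^{\Lambda m}$ around $\hg^iy_R$. Let $I_i(R)$ be the set of indices $(k,a)$, $k\ge bm$, for which the support of $\zeta(e^k\cdot-a)$ meets $B_i$. Put $I(R)=\bigcup_iI_i(R)$. By~\eqref{e.path},
\[
L^m1_R=(1_{B_m}L)\cdots(1_{B_1}L)\,1_R ,
\]
and likewise for $\bar L$. By~\eqref{e.kick}, the factor $1_{B_i}L$ depends only on the variables indexed by $I_i(R)$. Hence $\Delta1_R$ depends only on the variables indexed by $I(R)$. If the sets $I_i(R)$ are pairwise disjoint, then the factors are independent and $\EE[\Delta1_R]=0$.

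Write $(W\psi(x))^p$ as a product of $p$ \emph{rows}, each equal to $W\psi(x)$. A row is a word in the letters $P$, $\Delta$ and $V_i'$. There are $pn$ \emph{occurrences} of $\Delta$ in all. We order the letters row by row, and from left to right within a row.

In each occurrence $o$, substitute $\Delta=\sum_{R_o}\Delta1_{R_o}$. A term of the resulting sum has zero expectation unless every $o$ satisfies one of two conditions: the sets $I_i(R_o)$ are not pairwise disjoint, or $I(R_o)$ intersects $I(R_{o'})$ for some $o'\ne o$.

\smallskip
\emph{Step 2: domination.} In the remaining terms, replace $\Delta$ by $L^m+P$, replace $V_i'$ by its total variation kernel, and replace $\psi$ by $1$. All letters are now positive kernels of mass at most $1$. For each value of the random variables, they define a measure on $p$-tuples of trajectories. Let $y_o$ be the point reached at the end of the occurrence $o$. Say that $o$ \emph{meets} $o'$ if
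\[
d(\hg^iy_o,\hg^{i'}y_{o'})\le\delta e^{2\Lambda m}\quad\text{for some }1\le i,i'\le m ,
\]
where $i\ne i'$ is required if $o=o'$. This inequality holds whenever $I_i(R_o)$ intersects $I_{i'}(R_{o'})$. So it suffices to bound the mass of the set of tuples in which every occurrence meets some occurrence. We do this for each fixed value of the random variables.

\smallskip
\emph{Step 3: counting.} Call an occurrence \emph{regular} if the two letters just before it in its row exist and belong to $\{P,\Delta\}$. Together with the occurrence, they form its \emph{window}. By the form of the $V_i$, at most $2p$ occurrences are irregular.

Call a regular occurrence $o$ \emph{costly} if $y_o\in\Rec$, or if $y_o\in\Near(\hg^iy_{o'})$ for some $0\le i\le2m$ and some $o'$ that precedes the window of $o$. We need two facts.

(i) \emph{A regular $o$ that meets itself or an earlier $o'$ is costly.} This is immediate unless $o'\ne o$ lies in the window of $o$. In that case, \eqref{e.path} puts $y_{o'}$ within $\delta e^{2\Lambda m}$ of $\hg^{km}y_o$, with $k\in\{1,2\}$. Then $d(\hg^iy_o,\hg^{km+i'}y_o)\le2\delta e^{3\Lambda m}\le\sigma$, so $y_o\in\Rec$.

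(ii) \emph{If two regular occurrences with disjoint windows meet the same $o'$, the later one is costly.} Denote their endpoints by $y_1,y_2$. For $e=1,2$, the point $\hg^{i_e}y_e$ is within $\delta e^{2\Lambda m}$ of $\hg^{k_e}y_{o'}$. Put $k=\max(k_1,k_2)$. Then the two points $\hg^{i_e+k-k_e}y_e$ are within $2\delta e^{3\Lambda m}\le\sigma$ of each other, and both exponents are at most $2m$. This proves (ii).

Suppose that every occurrence meets some occurrence, and let $s$ be the number of costly ones. Taking every third regular occurrence, we obtain a family of at least $(pn-2p)/3$ occurrences with disjoint windows. By (i), each non-costly member of the family meets a later occurrence. By (ii), these later occurrences are distinct. By (i) again, each of them is costly or irregular. Therefore
\[
\frac{pn-2p}3\le s+(s+2p),\qquad\text{that is,}\qquad s\ge\frac{p(n-8)}6 .
\]
Taking every third costly occurrence, we get at least $p(n-8)/18$ costly occurrences with disjoint windows.

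\smallskip
\emph{Step 4: integration.} Fix such a set of occurrences; there are at most $2^{pn}$ choices. The kernel of a window is a sum of at most $8$ products of $3m$ level-$m$ operators. Given everything that precedes the window of $o$, being costly means that $y_o$ lies in $\Rec$ or in one of at most $pn(2m+1)$ fixed sets $\Near(z)$. By Lemma~\ref{l.spread}, this has mass at most $Cpn\,m^5e^{-\chi m}\le e^{-\chi m/2}$.

Integrating from the last letter to the first, we obtain
\[
\EE\,|W\psi(x)|^p\le2^{pn}e^{-\chi mp(n-8)/36}.\qedhere
\]
\end{proof}

\subsection{Induction on the scales}

We use formal power series $Y=\sum_{k\ge0}t^kY_k$ with operator coefficients. At stage $j$ they carry the submultiplicative norm
\[
\|Y\|=\sum_ke^{\kappa mk}\|Y_k\|,\qquad m=m_j .
\]
The norms $\|Y\|_\ao$, $\|Y\|_\oa$ and $\|Y\|_\al$ are defined in the same way. Put
\[
\bar X_j=F(\bar L_{m_j})^{m_j/m_0},\qquad G_j=(1-t\bar X_j)^{-1}.
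\]
The inductive statement is the $\SF_{m_j}$-measurable condition
\begin{equation}\tag{$I_j$}
\|G_j\|\le e^{\eta m_j}.
\end{equation}
It holds for $j=0$, because $\bar X_0=0$.

Assume $(I_j)$. Write $\bar X=\bar X_j$, $G=G_j$ and $X=F(L)^{m/m_0}$, so that $\bar X_{j+1}=X^A$. Define
\[
H_0=t\Delta,\qquad H_1=(tP+t^2GP^2)\,t\Delta,\qquad H=H_0+H_1 .
\]
Then $\|H_0\|\le e^{\kappa m}$ and
\begin{equation}\label{e.triv}
\|H\|\le e^{\kappa m}\big(1+e^{\kappa m}+e^{2\kappa m}\|G\|\big)\le e^{2\eta m}.
\end{equation}
Lemma~\ref{l.smooth} gives $\|P\|_\oa\le e^{Km}$, $\|\bar X\|_\oa\le2e^{Km}$ and $\|L^m\|_\oa\le e^{KAm}$. We also have $G=1+t\bar XG$ and $\|\Delta\|_\al\le2e^{\Lambda m}$. It follows that
\begin{equation}\label{e.reg}
\begin{gathered}
\|H_1\|_\oa,\ \|G\|_\al,\ \|H_0\|_\al,\ \|H\|_\al\le e^{(K+1)m},\\
\|H_0\|_\oa\le e^{(K+1)Am}.
\end{gathered}
\end{equation}

\begin{lemma}\label{l.good}
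Assume $(I_j)$. With conditional probability at least $1-Ce^{-m}$,
\begin{equation}\label{e.good}
\|H^\ell\|_\ao\le e^{-(K+2)m}\qquad\text{and}\qquad\|H_0^{A\ell}\|_\ao\le e^{-(K+2)Am}.
\end{equation}
\end{lemma}

\begin{proof}
Let $(Y,n)$ be $(H,\ell)$ or $(H_0,A\ell)$, and write $Y^n=\sum t^kW_k$. Fix an even $p\ge4d(K+3)/(\alpha c)$. Let $\psi$ be a real function with $|\psi|\le1$ and $\|\psi\|_\alpha\le Ce^{mn}$.

Expanding $G=\sum t^i\bar X^i$ writes each $W_k$ as a sum of scalar multiples of words of the kind in Lemma~\ref{l.moment}. By the computation in~\eqref{e.triv}, these scalars, weighted by $e^{\kappa mk}$, add up to at most $e^{2\eta mn}$. As $n\ge32$, Minkowski's inequality gives
\[
\sum_ke^{\kappa mk}\sup_x\big(\EE|W_k\psi(x)|^p\big)^{1/p}\le Ce^{2\eta mn}e^{-3cmn/4}.
\]
Apply to each $W_k\psi$ the elementary inequality
\[
\|u\|\le C\big(\rho^{-d/p}\|u\|_{L^p(\mathrm{vol})}+\rho^\alpha\|u\|_\alpha\big),\qquad\rho^\alpha=e^{-(K+3)mn}.
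\]
By the choice of $p$, we have $\rho^{-d/p}\le e^{cmn/4}$. By~\eqref{e.reg}, the H\"older terms contribute at most $Ce^{-mn}$ in total. Hence
\[
\EE\sum_ke^{\kappa mk}\|W_k\psi\|\le Ce^{2\eta mn}e^{-cmn/2}.
\]

Now take a Lipschitz partition of unity at scale $\rho'=e^{-cmn/(4d)}$. It consists of at most $Ce^{cmn/4}$ functions $\psi_i$ of the above kind. Choose a point $x_i$ in the support of each $\psi_i$. Every $u\in C^\alpha$ equals $\sum_iu(x_i)\psi_i$, up to an error of supremum norm at most $C\rho'^\alpha\|u\|_\alpha$. We treat this error with~\eqref{e.triv}, and obtain
\[
\EE\|Y^n\|_\ao\le Ce^{2\eta mn}\big(e^{-cmn/4}+e^{-2c_1mn}\big)\le Ce^{-3c_1mn/2}.
\]
By Markov's inequality, $\|Y^n\|_\ao\le e^{-c_1mn}$ with probability at least $1-Ce^{-c_1mn/2}$. It remains to recall that $c_1\ell\ge K+2$.
\end{proof}

\begin{lemma}\label{l.step}
Conditions $(I_j)$ and~\eqref{e.good} imply $(I_{j+1})$. If $j\ge1$, they also imply
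\[
\|\bar X_{j+1}\|_\ao\le e^{-\kappa m_{j+1}/2}.
\]
\end{lemma}

\begin{proof}
Since $\bar X_{j+1}=X^A$ and $m_{j+1}=Am$, it suffices to prove the following bounds, the second one only for $j\ge1$:
\begin{equation}\label{e.goal}
\|(1-tX)^{-1}\|\le e^{\eta Am},\qquad\|(1-tX)^{-1}\|_\ao\le e^{\kappa Am/2}.
\end{equation}
Combining~\eqref{e.reg} and~\eqref{e.good}, we get
\[
\|H_0^{A\ell+1}\|\le e^{-Am},\qquad\|H^\ell H_1\|\le e^{-m},\qquad\|H^\ell G\|_\ao\le e^{-m}.
\]
By the first of these, $U=(1-H_0)^{-1}$ satisfies
\[
\|U\|\le Ce^{\kappa A\ell m}=Ce^{\eta Am/2}\le Ce^{m/4}.
\]
If $j=0$, then $X=\Delta$ and $(1-tX)^{-1}=U$, so we are done.

Let $j\ge1$, and put $\Sigma=\sum_{i<\ell}H^i$. Since $(1-H)U=1-H_1U$, we have
\[
(1-H)(\Sigma+H^\ell U)=1-H^\ell H_1U,\qquad\|H^\ell H_1U\|\le\tfrac12 .
\]
Together with~\eqref{e.triv}, this yields
\[
\|(1-H)^{-1}\|\le Ce^{(2\ell+A/2)\eta m}\le e^{m/2}.
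\]
We also have $(1-H)^{-1}G=\Sigma G+(1-H)^{-1}H^\ell G$. Therefore
\begin{equation}\label{e.HG}
\begin{gathered}
\|(1-H)^{-1}G\|\le Ce^{(2\ell+1+A/2)\eta m},\\
\|(1-H)^{-1}G\|_\ao\le Ce^{(2\ell+1)\eta m}.
\end{gathered}
\end{equation}

It remains to pass from $H$ to $X$. We have $X-\bar X=\Delta+\Gamma(L)-\Gamma(\bar L)$ and $G=1+t\bar X+t^2G\bar X^2$. Hence
\[
1-tX=(1-t\bar X)(1-H-Z),
\]
where
\[
Z=tG\big(\Gamma(L)-\Gamma(\bar L)\big)+t^2(\bar X-P)\Delta+t^3G(\bar X^2-P^2)\Delta .
\]
Lemma~\ref{l.tiny} and $(I_j)$ give $\|Z\|\le e^{-m}$, so $\|(1-H)^{-1}Z\|\le1/2$. Since
\[
(1-tX)^{-1}=\big(1-(1-H)^{-1}Z\big)^{-1}(1-H)^{-1}G ,
\]
the series $(1-tX)^{-1}$ satisfies both bounds in~\eqref{e.HG}, up to a factor $2$. By~\eqref{e.const}, $2\ell+1<A/2$ and $(2\ell+1)\eta<\kappa A/2$. This proves~\eqref{e.goal}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.main}]
By Lemmas~\ref{l.good} and~\ref{l.step}, the induction continues through all stages, except on an event of probability at most $\sum_jCe^{-m_j}\le Ce^{-m_0}$.

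Suppose that it does, and let $m=m_j$ with $j\ge2$. Both $L_\omega$ and $\bar L_m$ are level-$m$ operators. By Lemma~\ref{l.tiny} and~\eqref{e.close},
\[
\|F(L_\omega)^{m/m_0}-\bar X_j\|_\ao\le e^{-2m}+me^{\Lambda m}\delta^\alpha .
\]
Hence $\|F(L_\omega)^{m_j/m_0}\|_\ao\le2e^{-\kappa m_j/2}$. Since $\|F(L_\omega)\|\le1$, the sequence $\|F(L_\omega)^n\|_\ao$ is non-increasing. For $m_j\le m_0n<m_{j+1}$ it is thus at most $2e^{-\kappa m_0n/(2A)}$.
\end{proof}

\subsection{Proof of Theorem~\ref{t.A}}

\emph{Choice of the parameters.} By the Borel--Cantelli lemma, almost every $\omega$ has the following property: for all rational $\chi$ and $\tilde\lambda$, it belongs to the exceptional event of Proposition~\ref{p.main} for only finitely many $m_0$. Take such an $\omega$, and suppose that $g=g_\omega$ satisfies (H2).

Choose a rational $\chi\in(0,1]$ with $\lim\frac1n\max S_n\phi+2\chi<\log\lambda$. This determines $\kappa_0$. Then choose a rational $\tilde\lambda$ with $\lambda<\tilde\lambda<\lambda e^{\kappa_0/2}$.

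For some $n_0$ we have $\|L_\omega^{n_0}\|<1/2$, and all backward orbits of $g$ of length $n_0$ have weight less than $e^{-2\chi n_0}$. By continuity and compactness, these strict inequalities hold for all products and paths of length $n_0$ at level $m_0$, once $m_0$ is large. Cutting longer products and paths into pieces of length $n_0$, we see that $\omega$ is $m_0$-admissible for all large $m_0$. We can therefore fix $m_0$ for which the conclusion of Proposition~\ref{p.main} holds.

\smallskip
\emph{Quasi-compactness.} Write $F=F(L_\omega)$ and $\vartheta=e^{-\kappa_0m_0/2}$. From now on, constants may depend on $\omega$. We know that $\|F^n\|\le1$ and $\|F^n\|_\ao\le C\vartheta^{2n}$. Mollifying $u$ at the scale $\vartheta^{2n/\alpha}$ gives $\|F^nu\|\le C\vartheta^n\|u\|_{\alpha/2}$. So the Banach space
\[
\SB=\Big\{u\in C^0(M,\mathbb C):\ \sup_{n\ge0}\vartheta^{-n}\|F^nu\|<\infty\Big\}
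\]
satisfies $C^{\alpha/2}\subset\SB\subset C^0$, with continuous inclusions.

On $\SB$, the operator $F$ has norm at most $\vartheta$. The operator $S$ is compact on $\SB$, since it maps $C^0$ boundedly into $C^\alpha$. Thus $L_\omega^{m_0}=F+S$ has essential spectral radius at most $\vartheta$ on $\SB$. Its spectral radius on $\SB$ is at least $(\lambda/\tilde\lambda)^{m_0}>\vartheta$, because $1\in\SB$. That radius is then the modulus of an eigenvalue, so it equals $(\lambda/\tilde\lambda)^{m_0}$.

Let $\Pi$ be the finite-rank spectral projection for the eigenvalues of maximal modulus. Then~\eqref{e.RPF} holds for $\beta=\alpha$. Put $E=\Pi(C^\alpha)$ and $n_E=\dim E$. Add a constant to $\phi$, so that $\lambda=1$.

For $u\in C^\alpha$, the function $\SL\Pi u-\Pi\SL u$ is a sum of generalized eigenfunctions of $\SL^{m_0}$ with unimodular eigenvalues. Its iterates tend to zero by~\eqref{e.RPF}, so it vanishes. Hence $E$ is $\SL$-invariant, with unimodular eigenvalues. Also $E\ne0$, since $\|\SL^n1\|\ge1$. In particular, for $n\ge1$,
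\begin{equation}\label{e.poly}
\|\SL^{\pm n}|_E\|\le Cn^{n_E},\qquad\|\SL^n\|=\|\SL^n1\|\le Cn^{n_E}.
\end{equation}

\smallskip
\emph{Regularity.} Let $\iota:E\to C^\alpha$ be a linear right inverse of $\Pi$. For $e\in E$, put $e_n=\SL^n\iota(\SL^{-n}e)$. Then $\|e_n-e\|$ decays exponentially, while $\|e_n\|_\alpha$ grows at most exponentially. So the elements of $E$ are H\"older, with some exponent $\beta_0>0$.

Finally, let $u\in C^\beta$. By mollification, $u=\sum_{j\ge1}u_j$ with
\[
\|u_j\|\le Ce^{-\beta j}\|u\|_\beta,\qquad\|u_j\|_\alpha\le Ce^j\|u\|_\beta .
\]
From~\eqref{e.poly} and the case $\beta=\alpha$ of~\eqref{e.RPF},
\[
\|\Pi u_j\|\le Cn^{n_E}\big(n^{n_E}\|u_j\|+\tau^n\|u_j\|_\alpha\big)\qquad(n\ge1).
\]
Taking $n$ equal to a large multiple of $j$, we get $\|\Pi u_j\|\le Ce^{-\beta j/2}\|u\|_\beta$. Define $\Pi u=\sum_j\Pi u_j$. Then
\[
\|\SL^n(u-\Pi u)\|\le C\|u\|_\beta\sum_j\min\{\tau^ne^j,\ n^{n_E}e^{-\beta j/2}\},
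\]
which decays exponentially in $n$. This decay determines $\Pi u\in E$ uniquely, so $\Pi$ is linear and does not depend on $\beta$. \qed

\section{Existence of the equilibrium states}

\textbf{Standing hypothesis of this section and the next.} The map $g$ satisfies the conclusion of Theorem~\ref{t.A}, and $\phi$ is normalized so that $\lambda=1$.

\medskip
We have not assumed transitivity, so $\SL|_E$ may have Jordan blocks and its eigenfunctions may vanish. To deal with this, consider
\[
u_z=\sum_{n\ge0}z^{-n}\SL^n1=1+z^{-1}\SL u_z\qquad(z>1).
\]
By~\eqref{e.RPF}, this function of $z$ extends meromorphically near $z=1$:
\[
u_z=\sum_{k\ge0}(z-1)^{-k}a_k+O(z-1).
\]
The sum is finite, $a_0$ is continuous, and $a_k\in E$ for $k\ge1$. There really is a pole. Otherwise $u=\sum\SL^n1$ would be bounded, and $\SL u=u-1\le(1-1/\sup u)\,u$ would give $\lambda<1$.

Let $k(x)$ be the largest $k$ with $a_k(x)\ne0$, and put $h(x)=a_{k(x)}(x)$. Since $u_z\ge1$, the function $h$ is well defined, positive and bounded. The equation for $u_z$ gives $k(y)\le k(g(y))$ and
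\begin{equation}\label{e.h}
h(x)=1_{\{k(x)=0\}}+\sum_{g(y)=x,\ k(y)=k(x)}e^{\phi(y)}h(y).
\end{equation}
Put $q(y)=e^{\phi(y)}h(y)/h(g(y))$ if $k(y)=k(g(y))$, and $q(y)=0$ otherwise. By~\eqref{e.h}, the operator
\[
Qu(x)=\sum_{g(y)=x}q(y)u(y)
\]
satisfies $Q1\le1$, with equality exactly on $\{k\ge1\}$.

\begin{lemma}\label{l.var}
Every invariant probability satisfies $\hf_\mu+\int\phi\,d\mu\le0$. The invariant probabilities for which equality holds are exactly the $Q$-stationary probabilities carried by $\{k\ge1\}$.
\end{lemma}

\begin{proof}
Since $k\circ g\ge k$, we have $k\circ g=k$ almost everywhere. Hence
\[
\log h-\log h\circ g=\log q-\phi
\]
almost everywhere, and this function is bounded above. Its integral is zero: truncate $\log h$, and apply monotone convergence to the positive and negative parts. By Jensen's inequality,
\[
\hf_\mu+\int\phi\,d\mu=\int\sum_{g(y)=x}p_\mu(y)\log\frac{q(y)}{p_\mu(y)}\,d\mu(x)\le\int\log Q1\,d\mu\le0 .
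\]
Equality holds if and only if $Q1=1$ and $p_\mu=q$ on almost every fiber. In that case $\mu$ is $Q$-stationary.

Conversely, let $\mu$ be $Q$-stationary and carried by $\{k\ge1\}$. The identity $Q(u\cdot w\circ g)=w\,Qu$ shows that $\mu$ is $g$-invariant and that $p_\mu=q$.
\end{proof}

Fix $k\ge1$, and put $M_k=\{x:k(x)=k\}$ and $Y_k=\{x:k(x)\le k\}$. The set $Y_k$ is closed, $g^{-1}(Y_k)\subset Y_k$, and $a_k=h1_{M_k}$ on $Y_k$. Hence
\[
Q^nu(x)=\frac{\SL^n(a_ku)(x)}{h(x)}\qquad(x\in M_k).
\]
For $x\in M_k$, $\beta\le\beta_0$ and $u\in C^\beta$, Theorem~\ref{t.A} now gives
\begin{equation}\label{e.Q}
|Q^nu(x)-T_{x,u}(n)|\le\frac{C\tau^n\|a_ku\|_\beta}{h(x)},\qquad T_{x,u}(n)=\frac{\SL^n\Pi(a_ku)(x)}{h(x)} .
\end{equation}
The sequence $T_{x,u}$ is a combination of terms $n^i\xi^n$ with $|\xi|=1$, and it is bounded. So only the terms with $i=0$ occur:
\[
T_{x,u}(n)=\sum_\xi c_\xi(x,u)\,\xi^n .
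\]
Here $\xi$ ranges over a fixed finite set, which we take to contain $1$. It follows that the Ces\`aro means of the measures $Q^n(x,\cdot)$ converge to a probability $\mu_x$ on $Y_k$, and that $\int u\,d\mu_x=c_1(x,u)$.

\begin{lemma}\label{l.tail}
For $x\in M_k$ and $0<t<1$ we have $\mu_x\{a_k\le t\}\le C_x\sqrt t$. Moreover, $\mu_x$ is carried by $M_k$ and is $Q$-stationary.
\end{lemma}

\begin{proof}
Let $u=\max\{0,\min\{1,2-a_k/t\}\}$. Then $0\le a_ku\le2t$ on $Y_k$, and $\|a_ku\|_{\beta_0}\le C$ uniformly in $t$. By~\eqref{e.poly} and~\eqref{e.Q},
\[
|T_{x,u}(n)|\le C_x(tn^{n_E}+\tau^n).
\]
Choose a polynomial $\sum\gamma_iz^i$ that equals $1$ at $z=1$ and vanishes at the other frequencies $\xi$. Then $c_1(x,u)=\sum_i\gamma_iT_{x,u}(n+i)$ for every $n$. Taking $n$ with $\tau^n\approx t$ gives the first claim. Letting $t\to0$, we get $\mu_x(M_k)=1$.

For continuous $w$, the function $Qw$ is bounded and continuous on $M_k$, which is relatively open in $Y_k$. So weak convergence of the Ces\`aro means gives $\int Qw\,d\mu_x=\int w\,d\mu_x$.
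\end{proof}

\section{Proof of Theorems~\ref{t.B} and~\ref{t.C}}

\begin{proof}[Proof of Theorem~\ref{t.B}]
(1) Some $M_k$ with $k\ge1$ is non-empty. By Lemmas~\ref{l.var} and~\ref{l.tail}, the maximum equals $0=\log\lambda$, and it is attained by each $\mu_x$.

Let $\mu$ be a folding equilibrium state. On $L^2(\mu)$, the operator $Q$ is the adjoint of $u\mapsto u\circ g$. By the mean ergodic theorem, the ergodic component of $\mu$-almost every $x$ is therefore $\mu_x$.

For $x\in M_k$, the functional $u\mapsto\int u\,d\mu_x$ factors through $u\mapsto\Pi(a_ku)\in E$. So these measures span a space of dimension at most $n_E$. Distinct ergodic measures are linearly independent, and $k$ takes finitely many values. This proves (1).

\smallskip
(2) Let $\mu$ be an ergodic folding equilibrium state. It is carried by one $M_k$, and it equals $\mu_x$ for some $x$. Let $\mathcal A$ be the Borel $\sigma$-algebra, and let $\mathcal T=\bigcap_ng^{-n}\mathcal A$. Then
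\begin{equation}\label{e.mart}
(Q^nu)\circ g^n=\EE_\mu[u\mid g^{-n}\mathcal A]\longrightarrow\EE_\mu[u\mid\mathcal T]\quad\text{in }L^2(\mu).
\end{equation}
If $u$ is H\"older and $\Pi(a_ku)=0$, then $Q^nu\to0$ boundedly by~\eqref{e.Q}, so $\EE_\mu[u\mid\mathcal T]=0$. Thus the conditional expectation on $\mathcal T$ has finite rank, and $\mathcal T$ is finite modulo $\mu$. By ergodicity, its $p$ atoms are permuted cyclically. Let $\mu_i$ be the normalized restrictions of $\mu$ to these atoms.

By~\eqref{e.mart}, $Q^{pn}u\to\int u\,d\mu_i$ in $L^2(\mu_i)$. By~\eqref{e.Q} and dominated convergence, the Ces\`aro limit of $|T_{x,u}(pn)-\int u\,d\mu_i|^2$ vanishes for $\mu_i$-almost every $x$. As $T_{x,u}$ is a trigonometric polynomial, this forces $T_{x,u}(pn)=\int u\,d\mu_i$ for all $n$.

Now use~\eqref{e.Q} on $\{h>t\}$, and Lemma~\ref{l.tail} on its complement:
\[
\Big\|Q^{pn}u-\int u\,d\mu_i\Big\|_{L^1(\mu_i)}\le C\|u\|_\beta\Big(\frac{\tau^n}t+\sqrt t\Big).
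\]
For $t=\tau^{2n/3}$, the right-hand side is at most $C\tau^{n/3}\|u\|_\beta$. The decay of correlations follows, since $\int(w\circ g^{pn})u\,d\mu_i=\int w\,Q^{pn}u\,d\mu_i$. (The case $\beta>\beta_0$ follows from the case $\beta=\beta_0$.)

Gordin's theorem~\cite{Go} states that, in an ergodic system $(T,\mathcal A,\mathsf m)$, a centered function $w\in L^2$ satisfies the central limit theorem if
\[
\sum_n\big\|\EE[w\mid T^{-n}\mathcal A]\big\|_{L^2}<\infty .
\]
We apply it to $g^p$, $\mu_i$ and $w=S_pu-p\int u\,d\mu$. The series converges because the functions $Q^{pn}w$ are uniformly bounded and exponentially small in $L^1(\mu_i)$. The limit law does not depend on $i$, since $g_*$ permutes the $\mu_i$ and $S_nu\circ g-S_nu$ is bounded. This proves (2).

\smallskip
(3) By exactness, the sets $g^{-n}(x)$ become dense as $n\to\infty$. So every non-empty $Y_k$ equals $M$, and $k(\cdot)$ is a constant, which is at least $1$. Hence $h$ is a positive element of $E$ with $\SL h=h$. The powers of $\SL$ are then bounded, and $E$ is spanned by eigenfunctions.

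Let $\SL e=\xi e$ with $0\ne e\in E$. Then $w=e/h$ satisfies $Qw=\xi w$. If $|w|$ is maximal at $x$, strict convexity gives $w=\xi^nw(x)$ on $g^{-n}(x)$. So $w$ is constant and $\xi=1$.

Therefore $\Pi u=\nu(u)h$, where $\nu(u)=\lim\SL^nu/h$ is a positive functional, hence a measure, with $\SL^*\nu=\nu$. For H\"older $u$, the functions $Q^nu$ converge uniformly to $\int uh\,d\nu$. This gives uniqueness and $p=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.C}]
Apply the previous results to the constant potential $-\log N$, which satisfies (H2). Then $k\equiv1$, $h\equiv1$ and $Q=\SL$. Since $Q$ is power bounded, $E$ is spanned by eigenfunctions. Let $\nu_i$ be the components given by Theorem~\ref{t.B}(2) for all the ergodic folding equilibrium states. Let $p$ be a common multiple of their periods.

Let $Qe=\xi e$ with $0\ne e\in E$. The set where $|e|$ is maximal is closed and backward invariant, and $e(y)=\xi e(g(y))$ whenever $g(y)$ belongs to it. This set carries some $\mu_x$, hence an ergodic folding equilibrium state. For that measure, $e$ is a non-zero $\mathcal T$-measurable function, so $\xi^p=1$. Thus $Q^p$ is the identity on $E$, and $Q^{pn}u\to\Pi u$ uniformly and exponentially fast.

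For each $x$, the functional $u\mapsto\Pi u(x)$ is a $g^p$-invariant probability bounded by $p\mu_x$. Its density with respect to $\mu_x$ is $g^p$-invariant, hence $\mathcal T$-measurable. So this probability is a convex combination $\sum_iw_i(x)\nu_i$. The $\nu_i$ are linearly independent, so each $w_i$ is a linear combination of functions $\Pi u$. In particular, $w_i$ is H\"older.
\end{proof}

\section{Final comments}\label{s.final}

\subsection{The exceptional maps}

The words ``almost every'' cannot be removed. Take $\phi=0$ on $\mathbb T^2$. The map $(x,y)\mapsto(2x,y)$ has uncountably many ergodic folding equilibrium states. For irrational $a$, the transfer operator of $(x,y)\mapsto(2x,y+a)$ has infinitely many eigenvalues of maximal modulus, with smooth eigenfunctions.

Our theorems apply to almost every perturbation of these two maps. They apply equally to the product of the doubling map with an arbitrary $C^r$ diffeomorphism of a closed connected manifold, and to the $C^2$ non-uniformly hyperbolic endomorphisms of~\cite{ACS}.

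\subsection{Classical equilibrium states}

The folding entropy is at most the Kolmogorov--Sinai entropy. For a $C^2$ local diffeomorphism, Liu's inequality~\cite{Liu} bounds the difference by the integrated sum of the absolute values of the negative Lyapunov exponents.

Suppose that $\phi$ has a classical equilibrium state without negative exponents, as it does in the classes of~\cite{AM,OV,VV}. Then the two entropies agree for that measure. By Theorem~\ref{t.B}(1), $\log\lambda$ is the topological pressure, and every measure in Theorem~\ref{t.B}(1) is a classical equilibrium state.

In general the topological pressure can exceed $\log\lambda$. Our theorems then describe the transfer operator and the distribution of preimages, and make no claim about classical equilibrium states.

\end{document}
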